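# Bounds for On-Line Packet Scheduling on Arbitrary Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study distributed algorithms that deliver $N$ packets along given paths when every edge carries one packet per step. A schedule of length $O(C+D)$ always exists, where $C$ is the congestion and $D$ is the dilation, and Leighton, Maggs, and Rao asked whether an on-line algorithm can match it. Since 1997 the best bound for arbitrary paths has been $O(C+D+\log^{1+\epsilon}N)$. We give an algorithm that finishes in $O(C+D+\log N)$ steps with high probability, in the model where packets carry their paths and short control messages may be sent forward along those paths. We also show that in this model $O(C+D)$ steps do not suffice when $C=D$ is unbounded and $o(\log N)$. The algorithm runs a reversible network of queues, which it fills with dummy customers so that it starts in a product-form equilibrium.

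**Index Terms:** Packet Scheduling, Congestion and Dilation, Distributed Algorithms, Queuing Networks.

## I. Introduction

Store-and-forward routing is a basic task of communication networks and a common building block of distributed algorithms. Each of $N$ packets has to follow a given path, and an edge can carry one packet per step. The *congestion* $C$ is the largest number of paths through an edge, and the *dilation* $D$ is the length of the longest path. Every schedule needs $\max\{C,D\}$ steps.

Leighton, Maggs, and Rao [1] proved that $O(C+D)$ steps always suffice, and Leighton, Maggs, and Richa [2] showed how to compute such a schedule centrally. The question left open in [1] is whether the nodes can do as well *on-line*, with no global view of the paths. Rothvoß [7] also lists it as open. We are interested in bounds that hold with high probability (w.h.p.), meaning probability at least $1-1/N$.

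The on-line algorithm of [1] takes $O(C+D\log(ND))$ steps. Rabani and Tardos [3] obtained $O(C)+(\log^*N)^{O(\log^*N)}D+\log^{O(1)}N$. Ostrovsky and Rabani [4] improved this to $O(C+D+\log^{1+\epsilon}N)$ for every fixed $\epsilon>0$, which is, to our knowledge, the best earlier bound for arbitrary paths. An additive $O(\log N)$ term was known under structural assumptions. Leighton *et al.* [5] achieved it for bounded-degree leveled networks, with the depth in place of $D$, using control messages known as ghosts. Meyer auf der Heide and Vöcking [6] achieved it for shortest paths. Arbitrary paths are harder because the same packets can separate, overtake one another, and collide again many times.

### Overview of Our Results

Our main theorem obtains the additive $O(\log N)$ term with no assumption on the graph or on the way the paths intersect.

**Theorem 1.** *For any $0<\delta<1$, a distributed on-line algorithm delivers any $N$ packets along paths of congestion $C$ and dilation $D$ in $O(C+D+\log(N/\delta))$ steps with probability at least $1-\delta$. Each control message consists of $(\log\log(ND/\delta))^{O(1)}$ bits and port numbers.*

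Hence the optimal time $\Theta(C+D)$ is achieved on-line whenever $C+D=\Omega(\log N)$ (Corollary 1). Theorem 4 gives a lower bound for smaller parameters. Together they answer the question of [1] in our model: for an unbounded $k=k(N)$, all instances with $C,D\le k$ can be delivered in $O(k)$ steps if and only if $k=\Omega(\log N)$ (Corollary 2).

The model has two features that we rely on. A node may read the next few hops of a packet from its header, and it may send a short control message along these hops ahead of the packet. We do not claim Theorem 1 for the stricter form of local control in which information moves only inside packets.

Our technique comes from the analysis of algebraic gossip by Borokhovich, Avin, and Lotker [8]. They bound a stopping time by passing to a line of queues, letting the real customers enter at a low random rate, and adding dummy customers so that the system starts in the equilibrium given by Jackson's theorem. In [8] these changes are made only in the analysis and are justified by stochastic domination. We have no such domination for packets with different paths, so our algorithm actually creates the dummy customers and runs the queues.

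The queues are a slotted form of the preemptive last-come-first-served queues of Kelly [9], which El Gamal *et al.* [10] emulated to bound mean packet delay. We also use random delays [1], Beck's strategy of leaving only small components for a second stage [11], exponential edge prices [12], and an encoding argument in the style of Moser [13].

Section II describes the model and the queues. Section III treats short routes by the equilibrium argument. Section IV proves the upper and lower bounds. Section V gives the algorithm for few packets that the upper bound needs, and Section VI concludes. The longer calculations are in the Appendix.

## II. Preliminaries and Models

Logarithms are to base 2. We make no attempt to optimize constants.

### A. Network and Time Model

The network is a directed graph, possibly with parallel edges. Each node labels its outgoing edges by *port numbers*. Packets have distinct identifiers, and no path repeats an edge. The header of a packet holds its path, as a list of port numbers, and a few counters.

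Time is synchronous. In one step an edge can carry one packet and one control message from its tail to its head. Packets are never split or copied, and buffers are unbounded. Initially a node knows only its own ports, the packets that start at it, $\delta$, and upper bounds $N,C,D$. Nodes have private random coins.

### B. Stack Networks

A *stack network* is defined by a set of paths, called *routes*, and it runs in *ticks*. Each customer belongs to a route. An edge $e$ has an *entrance*, which holds at most one customer of each route, and a *stack*, whose customers are labeled 0 or 1. In each tick, $e$ gives one *turn* to each route through it, in a fixed order. On the turn of route $r$, the first applicable rule is used:

1. If a customer of $r$ is at the entrance, it is pushed onto the stack with label 0.
2. If the top customer belongs to $r$ and has label 0, its label becomes 1. We say that it *crosses* $e$.
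3. If the top customer belongs to $r$ and has label 1, it is popped.
4. Otherwise nothing happens.

After all turns, each popped customer moves to the entrance of the next edge of its route, or *completes* the route if there is none.

**Lemma 1.** *(a) The turn of $r$ is a bijection from pairs (entrance bit of $r$, stack) to pairs (bit indicating a pop, stack), and it preserves the number of customers. (b) At most one customer crosses an edge in a tick.*

*Proof.* (a) Each rule is injective and preserves the number of customers. The images of the four rules are: no pop, with a customer of $r$ labeled 0 on top; no pop, with a customer of $r$ labeled 1 on top; a pop, with any stack; and no pop, with no customer of $r$ on top. These sets partition all pairs.

(b) After a crossing, the top customer belongs to a route that has had its turn. Only rules 1 and 4 can then apply, and both preserve this property. ∎

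A stack network can be run in our model at two steps per tick. The tail of $e$ stores the entrance and the stack. A packet that is represented by a customer is transmitted when that customer crosses, which Lemma 1(b) permits. It then waits at the head until the customer is popped. In the first step of a tick the tail also reports the pops. The second step is used only in Section V.

We will twice count configurations with the following fact.

**Claim 1.** *For positive $b_1,\dots,b_m,\sigma$, at most $\prod_j(3\sigma b_j)$ vectors of positive integers satisfy $\sum_j i_j/b_j\le\sigma m$.*

*Proof.* The unit cubes $\prod_j(i_j-1,i_j]$ are disjoint and lie in a simplex of volume $\frac{(\sigma m)^m}{m!}\prod_j b_j$, and $m!\ge(m/3)^m$. ∎

## III. Linear Bound for Short Routes via Queuing Theory

We begin with the case in which the nodes have already been told which routes pass through them. It will serve as the basic step of the general algorithm. A packet may fail with a small constant probability, but the bound on joint failures is as good as if they were independent.

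**Theorem 2.** *Consider routes of at most $\ell$ edges, with at most $8\ell$ routes through any edge and one packet at the start of each route. Suppose that every node knows the routes through its edges and how they continue at that node. There is a procedure of $O(\ell)$ steps such that for every set $S$ of packets,*
$$\Pr(\text{no packet of }S\text{ completes its route})\le 64^{-|S|}.$$

*Proof.* We start the stack network in equilibrium and inspect it once, at the end. An empty route counts as completed.

Let $A=10^6$, $z=1/(A\ell)$, and $T=A^2\ell$. If $k_e$ routes use $e$, its stack is a word over $2k_e$ letters (route, label). Put $\rho_e=2k_ez\le1/2$. Let $\pi$ be the distribution in which all stacks and entrance bits are independent, each bit is 1 with probability $z/(1+z)$, and the stack of $e$ is the word $w$ with probability $(1-\rho_e)z^{|w|}$.

The nodes sample the initial state from $\pi$, which needs no communication, and run $T$ ticks. Before each later tick, a new customer appears at the first entrance of each route, independently with probability $z/(1+z)$. The packet of a route is represented by the first customer to occupy its first entrance. All other customers are dummies.

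The probability of a state under $\pi$ is proportional to $z^{\text{number of customers}}$. By Lemma 1(a), every turn preserves this distribution, with the pop bit replacing the entrance bit. Shifting the bits along the routes, discarding the last bit of each route, and drawing a new first bit also preserves it. So the state before tick $T+1$ has distribution $\pi$.

A packet can fail in two ways. The first is that no customer occupies its first entrance during the $T$ ticks. This has probability $(1+z)^{-T}\le2^{-A}=:\alpha$, independently for different routes.

The second is that its route has a customer in the final state. Fix $m$ routes, and first bound the probability that each has a customer in a stack. An *arrangement* assigns each of the $m$ routes to one of its edges and orders the routes assigned to each edge. The stack of $e$ contains customers of $j$ given routes in a given order with probability at most
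$$(1-\rho_e)(2z)^j(1-\rho_e)^{-(j+1)}\le(4z)^j,$$
as we see by summing over the $j+1$ words around them. An arrangement therefore appears with probability at most $(4z)^m$.

To count arrangements, insert the routes one at a time. For route $r$, number the available positions consecutively along its edges, and let $i_r$ be the chosen position. Then $i_r$ is at most $\ell$ plus the number of routes assigned to edges of $r$. An assigned route is counted for at most $8\ell$ routes $r$, so $\sum_r i_r\le9\ell m$. By Claim 1 there are at most $(27\ell)^m$ arrangements, and the probability in question is at most $(108/A)^m$.

A route has a customer at an entrance with probability at most $\ell z=1/A$, independently of the stacks and of the other routes. Thus $m$ given routes all have customers with probability at most $\beta^m$, where $\beta=109/A$. Splitting $S$ by the type of failure, its probability of failing entirely is at most
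$$\sum_{S'\subseteq S}\min\{\alpha^{|S'|},\beta^{|S\setminus S'|}\}\le(\sqrt\alpha+\sqrt\beta)^{|S|}\le64^{-|S|}.\qquad∎$$

## IV. Packet Scheduling on Arbitrary Paths

We now prove the upper bound, and then show that a dependence on $N$ cannot be avoided.

**Theorem 1** (restated). *All packets can be delivered in $O(C+D+\log(N/\delta))$ steps with probability at least $1-\delta$, using control messages of $(\log\log(ND/\delta))^{O(1)}$ bits and port numbers.*

*Proof.* We first reduce to logarithmic congestion and dilation. A *main stage* then delivers all packets except for components of logarithmic size, and a *clean-up stage* delivers these.

We may assume $C\le N$. Let $L=\max\{L_0,\lceil\log(6N^2D^2/\delta)\rceil\}$, where $L_0$ is a sufficiently large absolute constant.

**Epochs.** Each packet cuts its path into pieces of $L$ edges, the last possibly shorter. It draws a uniform delay $d\in\{1,\dots,\lceil6C/L\rceil\}$ and traverses its $j$th piece in *epoch* $d+j$. There are
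$$J=\lceil6C/L\rceil+\lceil D/L\rceil\le2ND$$
epochs. A given edge has more than $L$ pieces in a given epoch with probability at most $\binom CL(L/6C)^L\le2^{-L}$. It remains to run one epoch in $O(L)$ steps. Until the last part of the proof, "path" means the piece for this epoch, and congestion and dilation are at most $L$.

**The main stage.** Put
$$q=\lceil3\log L\rceil,\quad \ell=q^2,\quad M=\lceil L/\ell\rceil,\quad F=2003M,\quad \eta=2^{-q}.$$
Each packet $f$ cuts its path into at most $M$ *segments* of at most $\ell$ edges. It draws independent uniform *offsets* $o_f\in\{1,\dots,2000M\}$ and $\tau_f\in\{1,\dots,\ell\}$. It also keeps a *balance*, initially 0. An unfinished packet whose balance reaches 1 *retires* and waits for the clean-up stage.

The stage has $F$ *frames*. Suppose that $f$ has neither finished nor retired before frame $t$, and that $j$ is its first unfinished segment. If $y=t-o_f-2j\ge0$, then $f$ is *active* in frame $t$ with *lateness* $y$. A frame has two parts.

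*Scouting* lasts $2\ell$ steps, divided into $2q$ *blocks* of $q$ steps. Each active packet sends a *scout*, a control message that lists the uncrossed part of its segment. The scout requests the $i$th edge of the segment at step $\tau_f+i$. Each edge has a *price* $x$, which is set to $\eta$ when the frame begins, and it handles requests one at a time:

- The scout pays $x$. If its total payment is now at least 1, it stops.
- Otherwise it is *admitted* and passes over the edge, and $x$ is multiplied by $1+1/q$.
- At the end of every block, $x$ is replaced by $\max\{\eta,x/6\}$.

The edges that admitted the scout form the packet's route for this frame. The *fee* of the scout is the minimum of 1 and its total payment. The fee is stored at the end of the route.

*Moving* runs the procedure of Theorem 2 on these routes. A packet that completes its route adds the fee to its balance. It has then finished its segment, unless its scout was stopped, in which case it retires. A packet that does not complete its route *fails* the frame and stays at the node it has reached. All customers are then discarded.

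Part (a) of the next lemma shows that Theorem 2 applies, so the main stage takes $O(F\ell)=O(L)$ steps. Part (b) says that packets which raise a price pay a constant fraction of what they cost the others. The proof is in Appendix A.

**Lemma 2.** *Fix an edge and a frame. (a) At most $8\ell$ scouts are admitted. (b) Let $U$ be a set of packets such that in every block fewer than $q$ scouts of packets outside $U$ request the edge. Then the scouts of packets outside $U$ pay it at most $12\ell\eta+6u$ in total, where $u$ is the amount paid to it by admitted scouts of $U$.*

Call a packet *leftover* if it has not finished by the end of the main stage. Join two leftover packets if their paths share an edge, and call the resulting connected components *leftover components*. The following is proved in Appendix B.

**Lemma 3.** *With probability at least $1-N2^{-L}$, every leftover component has at most $24L$ packets.*

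**The clean-up stage.** A component of $O(L)$ packets has to be delivered in $O(L)$ steps with failure probability exponentially small in $L$. Section V proves that this can be done.

**Theorem 3.** *Let $\Lambda$ be a power of two known to the nodes. There is an algorithm of $O(\Lambda)$ steps that delivers any $n\le\Lambda$ packets with paths of at most $\Lambda$ edges with probability at least $1-2^{-\Lambda}$. Packets interact only at common edges, and control messages have $O(\log\Lambda)$ bits.*

All leftover packets run this algorithm on the rest of their paths, with $\Lambda$ the smallest power of two that is at least $24L$. Different components do not interact, so the theorem applies to each of them.

**The total time.** Every epoch uses fresh coins. At most $ND$ edges are used, and an epoch has at most $N$ components. The probability that anything goes wrong is therefore at most
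$$J(ND+2N)2^{-L}\le6N^2D^22^{-L}\le\delta.$$
The number of steps is $O(JL)=O(C+D+L)=O(C+D+\log(N/\delta))$.

During scouting, a control message holds at most $8\ell$ scouts. Each has at most $\ell$ port numbers and one amount. All amounts are multiples of $(2^qq^{8\ell}6^{2q})^{-1}$, so they take $O(\ell\log q)$ bits. During moving, an edge numbers its routes in order of admission, and two bits per route report whether a customer was popped and whether it is the packet. Thus a message has $\log^{O(1)}L$ bits and port numbers. ∎

Taking $\delta=1/N$ and comparing with the trivial lower bound gives the following.

**Corollary 1.** *If $C+D=\Omega(\log N)$, all packets are delivered on-line in $\Theta(C+D)$ steps w.h.p.*

The condition in this corollary cannot be dropped. The construction below adapts the counterexample of [1] for deterministic strategies that ignore the future paths of packets. Random wiring and many copies extend it to every algorithm in our model.

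**Theorem 4.** *Let $C$ be even, $h\ge1$, and $\log N\ge C2^{h+1}$. For every algorithm, even with control messages of unlimited length, there is an instance with at most $N$ packets, congestion $C$, and dilation $2h-1$ on which it needs at least $hC/2$ steps with probability at least $1/2$.*

*Proof.* Take one *bottleneck* edge for each vertex of a complete binary tree with $h$ levels, with the leaves at level 1. Place $C$ packets at the tail of every leaf bottleneck, and number them from 1 to $n=C2^{h-1}$. The tail of a bottleneck has only port 1, and its head has $n$ ports. The path of packet $i$ is $(1,i,1,i,\dots,1)$, with $2h-1$ entries.

We wire the graph level by level. Of the $C$ packets that use a non-root bottleneck, select a uniformly random half. If $i$ is selected, port $i$ of the head leads to the tail of the parent bottleneck. Every other port leads to its own chain of new nodes, on which the rest of the path can be followed. The congestion is $C$.

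Information moves only forward. So the order in which packets cross the bottlenecks of level $j$ is determined by the coins and by the selections below level $j$. (Packets that never cross are ranked last.) Given these, each selection at level $j$ consists of the last $C/2$ packets to cross with probability at least $2^{-C}$, independently. With probability at least $2^{-C2^h}=4^{-n}$, this happens at every non-root bottleneck. In that case, by induction, no packet crosses a bottleneck of level $j$ in the first $(j-1)C/2$ steps, and delivery takes at least $hC/2$ steps.

Since $N\ge16^n$, we can take $4^n$ disjoint, independently wired copies. At least one copy is slow with probability at least $1-(1-4^{-n})^{4^n}\ge1/2$. By averaging, some fixed wiring has this property. ∎

**Corollary 2.** *Let $k=k(N)\to\infty$. There is an algorithm that w.h.p. delivers every instance with at most $N$ packets and $C,D\le k$ in $O(k)$ steps if and only if $k=\Omega(\log N)$.*

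*Proof.* Sufficiency follows from Theorem 1. If $k\ne\Omega(\log N)$, then $k=o(\log N)$ along a subsequence. There, apply Theorem 4 with $C=2\lfloor k/2\rfloor$ and with $h\to\infty$ slowly enough that $2h-1\le k$ and $C2^{h+1}\le\log N$. ∎

## V. Few Packets Can Be Delivered in Linear Time

This section proves Theorem 3. We use a single stack network, with no scouts and no dummies. Packets enter it at random times, and each packet adapts the range of its entry time to the traffic it has seen.

*Proof of Theorem 3.* Let $K=2^{20}$. A *scale* is a number $W\in\{1,2,4,\dots,\Lambda\}$. The *windows* of scale $W$ are the intervals of ticks $(jKW,(j+1)KW]$ for $j\ge0$. Any two windows are disjoint or nested. The algorithm runs for $100K\Lambda$ ticks.

Until it is delivered, a packet makes a sequence of *flights*. A flight $g$ has a scale $W_g$ and a window $I_g$ of that scale, whose last tick is its *deadline*. Its route consists of the next $W_g$ edges of the packet's path, or all remaining edges if there are fewer. The route has a single customer, which is *launched* at the first entrance at the start of a uniformly random tick of $I_g$. Turns are ordered by packet identifier. The first flight has scale $\Lambda$ and uses the first window. Each later flight uses the first window of its scale that begins after the previous deadline.

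A flight *succeeds* if it completes its route. At the end of each tick, after the popped customers have moved, every edge checks whether a flight in its stack or entrance has reached its deadline. If so, the edge performs a *purge*: all flights in its stack and entrance are removed, and they all *fail*. Their packets stay where they are.

The head of the edge is told the number of pops and the size of each purge. The number of pops identifies the popped packets, because the customers labeled 1 are stacked in the order in which they crossed.

A flight $g$ keeps two counters, using records stored at the tails of the edges.

- The counter $a_g$ starts at 0. When $g$ reaches the entrance of an edge, it adds the number of flights removed there since $I_g$ began. When $g$ is removed, it adds the size of that purge.
- When $g$ crosses an edge, it computes $\sum1/W_{g'}$ over the flights $g'$ with $I_{g'}\supseteq I_g$ that have crossed this edge so far, including $g$ itself. The counter $V_g$ is the largest of these sums, or 0 if there is none.

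After a success, the next scale is $W_g^+=\min\{2W_g,\Lambda\}$. After a failure, $W_g^+$ is the smallest power of two that is at least
$$\max\{W_g/2,\ W_gV_g,\ a_g\},$$
or $\Lambda$ if that power exceeds $\Lambda$. For a failed flight put $r_g=2W_g^+/W_g\in\{1,2,4,\dots\}$.

Let $m$ and $s$ be the total numbers of failed and successful flights. A success at scale $\Lambda$ delivers the packet, and any other success doubles its scale. A failure multiplies the scale by $r_g/2$. Since the scale starts at $\Lambda$ and never exceeds $\Lambda$, summing over the packets gives
$$\sum_{g\text{ failed}}\log r_g\le m,\qquad s+\sum_{g\text{ failed}}\log r_g\le m+n.\tag{1}$$

The windows of one packet are disjoint, and a route does not repeat an edge. So a failed flight is counted at most once in the counters $a_g$ of a given packet. Also, a flight $g'$ contributes at most $\sum_{g:\,I_g\subseteq I_{g'}}W_g/W_{g'}\le1$ to the sum of $W_gV_g$ over that packet's flights. Hence, summing over the flights of any one packet,
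$$\sum_g a_g\le m,\qquad\sum_gW_gV_g\le m+s\le2m+n.\tag{2}$$

The key estimate is proved in Appendix C by running the stack network backwards.

**Lemma 4.** *For every $k\ge0$, $\Pr(m=k)\le16^n4^{-k}$.*

It follows that $\Pr(m\ge3\Lambda)\le\frac43 4^{-\Lambda}\le2^{-\Lambda}$. Suppose that $m<3\Lambda$ and that some packet is not delivered. Let $\Sigma$ be the sum of the scales of its flights, including the one it would make next. Each of its successes advanced it by $W_g$ edges, so the scales of its successes sum to at most $\Lambda$. After a failure, $W_g^+\le W_g/2+2W_gV_g+2a_g$. By (2),
$$\Sigma\le\Lambda+2\Lambda+\Sigma/2+2(2m+n)+2m\le\Sigma/2+23\Lambda.$$
Thus $\Sigma\le46\Lambda$. A flight of scale $W$ ends at most $2KW$ ticks after the previous deadline. So the packet's next flight would have ended by tick $92K\Lambda$, before the algorithm stops. This contradiction proves the theorem. ∎

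## VI. Conclusions

We have shown that packets can be delivered on-line along arbitrary paths in $O(C+D+\log N)$ steps. For growing $C=D$, the time $O(C+D)$ is attainable in our model exactly when $C+D=\Omega(\log N)$. Both stages of the algorithm rest on the invertibility of a turn in a stack network. It gives the product-form equilibrium in the main stage and the counting argument in the clean-up stage.

Several questions remain. Our scouts announce the routes so that the queues can start in equilibrium, and we do not know whether Theorem 1 holds when information moves only inside packets. We have not determined the exact delivery time for $C+D=o(\log N)$. Finally, the schedules of [1] need only constant-size buffers, while ours may need more.

## Appendix

### A. Proof of Lemma 2

(a) A scout is admitted only at a price below 1, so the price never exceeds 2. After $a$ admissions and $2q$ blocks, the price is at least
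$$\eta(1+1/q)^a6^{-2q}\ge2^{-q+a/q-6q}.$$
Hence $a\le q(7q+1)\le8\ell$.

(b) Let $x_b$ be the price at the start of block $b$, and let $x_b'$ be the price at its end, before the division. Let $u_b$ be the amount paid in this block by admitted scouts of $U$. Such a scout raises the price by $1/q$ times its payment. The other admissions of the block multiply the price by at most $(1+1/q)^q\le3$ in total. Therefore
$$x_b'\le3(x_b+u_b/q),\qquad x_1=\eta,\qquad x_{b+1}\le\eta+x_b'/6.$$
Summing over the $2q$ blocks gives $\sum_b x_b'\le6q\eta+\frac12\sum_b x_b'+3u/q$. The scouts of packets outside $U$ pay at most $q\sum_b x_b'\le12\ell\eta+6u$. ∎

### B. Proof of Lemma 3

**Lemma 3** (restated). *With probability at least $1-N2^{-L}$, every leftover component has at most $24L$ packets.*

For a set $S$ of packets, let $X(S)$ be the sum of the fees of all their scouts, including fees that were never collected. Put $\Phi(S)=|S|+X(S)$. We extend the definition of lateness to $t=F+1$.

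**Claim 2.** *Fix a set $S$ and, for each $f\in S$, a frame $t_f\le F+1$ and an integer $y_f\ge0$. Let $\mathcal E$ be the event that every $f\in S$ is active in frame $t_f$ with lateness $y_f$. Conditioned on any values of all the offsets,*
$$\mathrm E\big[\mathbf 1_{\mathcal E}\exp(\Phi(S)/2)\big]\le\prod_{f\in S}18\cdot2^{-y_f}.$$

*Proof.* Theorem 2 holds in each frame conditioned on everything that precedes its moving part. So any $k$ specified pairs (packet, frame) are all failures with probability at most $64^{-k}$.

On $\mathcal E$, let $t_f-u_f$ be the last frame up to $t_f$ in which $f$ is active with lateness 0. From then until $t_f$ the packet stays active. Its lateness rises by one after a failure and falls by one otherwise. So $u_f\ge y_f$, and $f$ fails at least half of the $u_f$ frames before $t_f$. Summing over the $u_f$ and over the sets of failed frames,
$$\Pr(\mathcal E)\le\prod_{f\in S}\sum_{u\ge y_f}2^u64^{-u/2}\le\prod_{f\in S}2\cdot4^{-y_f}.$$

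Next consider one frame, and condition on everything before its moving part. This fixes the fees $d_f\in[0,1]$, where $d_f=0$ for inactive packets. Let $\chi_f$ indicate that $f$ fails the frame, so that its balance grows by $d_f(1-\chi_f)$. We have $\exp(2d)-1\le7d$ on $[0,1]$. Expanding the product below and applying Theorem 2 to each term gives
$$\mathrm E\prod_{f\in S}\exp\big(d_f-2d_f(1-\chi_f)\big)\le\mathrm E\prod_{f\in S}\exp(-d_f)(1+7d_f\chi_f)\le\prod_{f\in S}\exp(-d_f)\Big(1+\frac{7d_f}{64}\Big)\le1.$$
Iterating over the frames, $\mathrm E\exp(X(S)-2Y)\le1$, where $Y$ is the sum of the final balances in $S$. Every balance is below 2, so $\mathrm E\exp\Phi(S)\le\exp(5|S|)$. The claim follows from the Cauchy–Schwarz inequality, since $\sqrt2\exp(5/2)<18$. ∎

*Proof of Lemma 3.* We first charge the leftover packets to a set $U$ of unlucky packets, and then show that $U$ has no large connected part.

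**Groups.** A *cell* is a triple (edge $e$, frame $t$, block $b$). Packet $f$ *hits* this cell if it is active in frame $t$, the edge $e$ is the $i$th edge of its current segment, and step $\tau_f+i$ lies in block $b$. A leftover packet that has not retired is *overdue*. Its lateness in frame $F+1$ is at least $M$.

Given an execution, form disjoint *groups* as follows. While some cell is hit by $q$ packets that are not yet in groups, make these $q$ packets a group. Then make each overdue packet that is not yet in a group into a group by itself. Let $U$ be the union of the groups. Lemma 2(b) applies to $U$ at every edge and in every frame.

Let $R$ be a set of leftover packets. Let $S$ be the union of the groups that contain a packet whose path shares an edge with a path of $R$. In particular, $R\cap U\subseteq S$. Every packet of $R\setminus U$ has retired, so its scouts paid at least 1 in total. Sum Lemma 2(b) over all frames and over the at most $L|R|$ edges used by $R$. The payments made by a scout at the edges that admit it add up to at most its fee. Hence
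$$|R\setminus U|\le12\ell\eta FL|R|+6X(S)\le|R|/2+6X(S),$$
because $\ell F=O(L)$, $\eta\le L^{-3}$, and $L\ge L_0$. Therefore
$$|R|\le2|S|+12X(S)\le12\Phi(S).\tag{3}$$
Taking $R$ to be a single packet shows that every leftover path shares an edge with a path of $U$.

**Witnesses.** A *site* is a cell or a packet. The edge of a site is the edge of the cell, or the first edge of the packet's path. Each edge has at most $2qF+L\le L^2$ sites. Call two edges adjacent if some path contains both. At most $L^8$ edges are within distance 4 of a given edge.

A *witness* is a rooted ordered tree in which each vertex carries a site and a set of packets, subject to three conditions:

- The set at a cell consists of $q$ packets whose paths use its edge. The set at a packet site is that packet alone.
- The sets are disjoint.
- The edges of the sites of a parent and a child are within distance 4.

A witness *occurs* if the packets at each cell hit that cell and the packets at the other sites are overdue.

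Let $R$ be a leftover component, and give each group in $S$ the site that created it. Suppose that two groups have paths that meet the same path of $R$, or meet two intersecting paths of $R$. Then their sites are within distance 4. Since $R$ is connected and each of its paths meets a group, the groups in $S$ can be arranged into an occurring witness. By (3), it suffices to exclude occurring witnesses whose set $S$ of packets has $\Phi(S)\ge2L$.

**The union bound.** Fix a witness with packet set $S$, and consider a packet $f$ at a cell $(e,t,b)$. The edge $e$ determines the segment of $f$ and the position within it. Hitting the cell with lateness $y$ therefore fixes $o_f$ and restricts $\tau_f$ to at most $q$ values. This has probability at most $q/(2000M\ell)\le q/(2000L)$, independently for different packets.

Apply Claim 2 and sum over the lateness values, with $y\ge0$ at cells and $y\ge M$ at packet sites. Then $\mathrm E[\mathbf 1_{\text{occurs}}\exp(\Phi(S)/2)]$ is at most a product with a factor $36q/(2000L)$ for each packet at a cell and a factor $36\cdot2^{-M}$ for each packet site. After summing over the choice of its packet set, a vertex contributes at most
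$$\max\Big\{\binom Lq\Big(\frac{36q}{2000L}\Big)^q,\ 36\cdot2^{-M}\Big\}\le\max\{16^{-q},\,36\cdot2^{-M}\}\le L^{-12}.$$

There are at most $4^k$ rooted ordered trees with $k$ vertices. There are at most $NL^3$ sites for the root and at most $L^{10}$ for each further vertex. Thus
$$\mathrm E\sum_{\text{occurring witnesses}}\exp(\Phi(S)/2)\le\sum_{k\ge1}4^kNL^3L^{10(k-1)}L^{-12k}\le N.$$
By Markov's inequality, a witness with $\Phi(S)\ge2L$ occurs with probability at most $N\exp(-L)\le N2^{-L}$. ∎

### C. Proof of Lemma 4

**Lemma 4** (restated). *The number $m$ of failed flights satisfies $\Pr(m=k)\le16^n4^{-k}$.*

An execution is determined by its launch ticks and has probability $\prod_g(KW_g)^{-1}$. We will describe it instead by how its flights end, and show that a failed flight has few possible endings. The first step is a bound on the flights that have passed a given edge.

**Claim 3.** *Fix an edge $e$ and a tick $t$. Summing over the flights $g$ that crossed $e$ by tick $t$ and have $t\in I_g$,*
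$$\sum_g\frac1{W_g(2+V_g)^2}\le20.$$

*Proof.* Divide these flights into 20 classes according to $\log W_g$ modulo 20. Order a class by decreasing scale, breaking ties by crossing time. Let $P_g$ be the sum of $1/W_{g'}$ over $g$ and its predecessors $g'$. All these windows contain $t$, so $I_{g'}\supseteq I_g$.

A predecessor that crossed before $g$ is included in the sum that $g$ computed at $e$. A predecessor that crossed after $g$ has a larger scale, and hence scale at least $KW_g$. It crossed during $I_g$, so by Lemma 1(b) there are at most $KW_g$ such predecessors. Thus $P_g\le V_g+1$. Since $1/W_g$ is the increment of $P$ at $g$, the class contributes at most
$$\sum_g\frac{1/W_g}{(1+P_g)^2}\le\int_0^\infty\frac{dx}{(1+x)^2}=1.\qquad∎$$

**The record of an execution.** The *skeleton* lists, for each packet, whether each of its flights succeeded, together with $r_g$ for each failure. It determines all scales and windows.

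Order the flights by deadline, then by increasing scale, then by identifier, and write $g'\prec g$ for this order. If $g'\prec g$, then either $I_{g'}$ ends before $I_g$ begins or $I_{g'}\subseteq I_g$.

For each edge $e$, let $\mathcal L_e$ list the flights removed at $e$, purge by purge in time order. Within a purge, list the stack from bottom to top and then the entrance by identifier.

Let $g$ be a failed flight. For an edge $e$ of its route, consider the flights $g'\in\mathcal L_e$ with $g'\prec g$ and $I_{g'}\subseteq I_g$. If there are $c_e$ of them, they leave $c_e+1$ gaps. Number these gaps consecutively along the route, starting at 1. The *index* $i_g$ is the number of the gap that contains $g$.

The *record* of the execution consists of:

- the skeleton;
- for each successful flight, the tick at which it completed its route;
- for each failed flight, its index, its state when removed (at the entrance, label 0, or label 1), and one bit that says whether it is the first flight of its purge.

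**Claim 4.** *The record determines the execution.*

*Proof.* Process the flights in the order $\prec$. When we reach $g$, the earlier flights of its packet have been processed, so its route is known. If $g$ failed, $i_g$ gives the edge $e$ where it was removed. It also gives the position of $g$ among the processed flights of $\mathcal L_e$, because those with windows before $I_g$ all precede it. The recorded state tells us whether the packet crossed $e$.

In this way we recover all routes and all lists $\mathcal L_e$. The extra bits cut the lists into purges, and the tick of a purge is the earliest deadline in it.

Now go backwards from the last tick, after which the network is empty. Given the state at the end of a tick, first restore the flights purged in that tick. The customers popped in the tick are those now at entrances, together with those recorded as completing in it. By Lemma 1(a) we can undo the turns one by one, in reverse order of identifiers. The customers that we then find at the first entrances of their routes are exactly those launched in this tick. Deleting them gives the state at the end of the previous tick. Thus we recover all launch ticks. ∎

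**Claim 5.** *In every execution, $\displaystyle\sum_{g\text{ failed}}\frac{i_g}{W_gr_g^2}\le182m$.*

*Proof.* The index $i_g$ is at most $W_g$ plus the number of flights $g'\prec g$ with $I_{g'}\subseteq I_g$ that were removed at an earlier edge of the route of $g$, or are listed before $g$ at its own edge. Consider such a $g'$, removed at edge $e$ in tick $t\in I_g$. A purge removes every flight at the edge, so there are two cases.

- The flight $g$ reached $e$ after this purge or was removed in it. Then $g'$ is counted in $a_g$.
- The flight $g$ had already crossed and left $e$. Let $b_g$ be the number of flights $g'$ of this kind.

So $i_g\le W_g+a_g+b_g$. We bound the contributions of the three terms. The terms $W_g$ contribute at most $m$, since $r_g\ge1$.

For the second terms, either $W_g^+\ge a_g$ or $W_g^+=\Lambda$. Hence
$$\frac{a_g}{W_gr_g^2}\le\frac{a_g}{2W_g^+}\le\frac12+\frac{a_g}{2\Lambda}.$$
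By (2), $\sum_ga_g\le nm\le\Lambda m$, so these terms contribute at most $m$.

For the third terms, each packet has at most one flight whose window contains $I_g$. So $W_gV_g\le n\le\Lambda$, and consequently $W_g^+\ge W_gV_g$ in all cases. This gives $2+V_g\le2+r_g/2\le3r_g$. Fix a failed flight $g'$ and apply Claim 3 to the edge and tick of its purge. The sum of $1/(W_gr_g^2)$ over the flights $g$ that count $g'$ in $b_g$ is at most $9\cdot20$. The third terms therefore contribute at most $180m$. ∎

*Proof of Lemma 4.* Fix a skeleton with $k$ failures. A successful flight has at most $KW_g$ possible completion ticks. A failed flight has 6 choices of state and bit. By Claims 1 and 5, there are at most $\prod_{g\text{ failed}}546\,W_gr_g^2$ index vectors. By Claim 4 and (1), the executions with this skeleton have total probability at most
$$\prod_{g\text{ failed}}\frac{6\cdot546\,W_gr_g^2}{KW_g}\le\Big(\frac{4\cdot3276}{K}\Big)^k.$$

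It remains to count skeletons. Write a success as $\mathsf S$, and a failure as $\mathsf F$ followed by $\log r_g$ letters $\mathsf U$. End the list of each packet with a separator. By (1), the word has at most $2k+2n$ letters, and we pad it to that length with separators. So there are at most $4^{2k+2n}$ skeletons, and
$$\Pr(m=k)\le16^n\Big(\frac{64\cdot3276}{2^{20}}\Big)^k\le16^n4^{-k}.\qquad∎$$
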